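\documentclass[10pt,conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\mN}{\mathcal N}
\newcommand{\mS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\title{The Dispersion of Degradable Quantum Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How much quantum information can be sent by $n$ uses of a channel if an error $\ve$ is tolerated? For every degradable channel whose optimal input is unique and has an output of full rank, we show that the answer is $nQ+\sqrt{nV}\,\Phi^{-1}(\ve)+o(\sqrt n)$. This covers the erasure and amplitude damping channels of positive capacity, and it can fail without uniqueness. For an arbitrary channel, the answer is the $n$-letter coherent information, up to $O(\sqrt n\log n)$.
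\end{abstract}

\section{Introduction}

A capacity describes a channel in the limit of infinitely many uses. Renner, Wolf, and Wullschleger~\cite{RWW} asked instead what can be sent with error $\ve$ through a channel that is available only once. They expressed this \emph{single-serving} capacity of a classical channel by smooth entropies, and they expected the same to be possible for quantum channels. Such expressions have since been found~\cite{BD,MW}. They contain, however, a maximum over all inputs. If the resource at hand consists of $n$ uses of a quantum channel, the inputs may be entangled across these uses, and it is not clear how large the maximum is. For classical channels, the corresponding problem is solved by Strassen's normal approximation~\cite{Str,Hay,PPV}.

Consider, as an example, the channel that erases a $d$-dimensional system with probability $p<1/2$. Its quantum capacity is $(1-2p)\log d$~\cite{BDS}. With $n$ uses and error $\ve$, random codes transmit
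\begin{equation}\label{erasure}
\Big(n(1-2p)+2\sqrt{np(1-p)}\;\Phi^{-1}(\ve)\Big)\log d+o(\sqrt n)\ ,
\end{equation}
where $\Phi$ is the standard normal distribution function. Can other codes do better? The converse that settles this question for the dephasing channel~\cite{TBR} does not help here. It remains valid if the receiver may talk back, and then the rate is already $(1-p)\log d$.

We prove that \eqref{erasure} is optimal. More generally, let $Q^\ve_n$ be the amount of quantum information that can be sent with error $\ve$ by $n$ uses of a channel. For a degradable channel that is \emph{regular} (Definition~\ref{regular}), and for all $0<\ve<1$, we show that
\[
Q^\ve_n=nQ+\sqrt{nV}\,\Phi^{-1}(\ve)+o(\sqrt n)\ ,
\]
where the capacity $Q$ and the \emph{dispersion} $V$ are the mean and the variance of one single-letter observable (Theorem~\ref{main}). Every degradable channel with a qubit input and positive capacity is regular. Some hypothesis of this kind is needed: we give a degradable channel for which the formula is false for every value of $V$ (Theorem~\ref{counter}). On the way, we show for \emph{every} channel that
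\[
Q^\ve_n=\max_{\rho}\big(H(B^n)-H(E^n)\big)+O(\sqrt n\log n)\ ,
\]
where $\rho$ is an input to the $n$ uses, $B^n$ is the output, and $E^n$ is the environment (Theorem~\ref{general}).

The converse has two steps. First, we replace the input of a code by one that performs almost as well and has almost maximal coherent information. Second, we let the receiver hand part of his system to the environment, so that the two hold equivalent halves. We show that the two halves see nearly the same log-likelihood ratio between the code and the optimal i.i.d.\ input. The code's deviation from that input then cancels from the bound.

\section{Notation and Previous Work}

\subsection{Codes and Coherent Information}

All spaces are finite-dimensional. Logarithms are natural, and the logarithm of a positive semidefinite operator is set to zero on its kernel. Subscripts denote marginals, also of vectors. We write $\{O\ge a\}$ for a spectral projector of $O$, and $\Pr[O\ge a]$ for its expectation in the state under consideration. The fidelity of two states is $\|\sqrt\mu\sqrt\nu\|_1^2$. We will use the standard inequality
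\begin{equation}\label{dom}
\mu_{XY}\le |X|\;1_X\otimes\mu_Y\ .
\end{equation}

A channel $\mN$ from $A$ to $B$ is given by an isometry $U:A\to B\otimes E$, and $\mN^c$ is the channel to $E$. We choose $B$ and $E$ minimal, so that $\mN(1)$ and $\mN^c(1)$ are invertible. Let $U_n=U^{\otimes n}$, $\bA=A^{\otimes n}$, and so on. The subscript $\setminus i$ means that site $i$ is traced out. An input state $\rho$ on $\bA$ has outputs $\rho_\bB$ and $\rho_\bE$, and \emph{coherent information}
\[
I(\rho)=H(\rho_\bB)-H(\rho_\bE)\ .
\]
Let $I_n=\max_\rho I(\rho)$. The quantum capacity is $Q=\lim_n I_n/n$~\cite{Llo,Dev}.

\begin{definition}
A \emph{code} of size $M$ and error $\ve$ is a unit vector $\psi\in R\otimes\bA$ together with a decoding channel from $\bB$ to $R'$, where $|R|=|R'|=M$, such that the decoded state has fidelity at least $1-\ve$ with the maximally entangled vector $\Omega\in R\otimes R'$. The largest possible value of $\log M$ is denoted by $Q^\ve_n$.
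\end{definition}

By linearity, mixed inputs are no better. Our upper bounds therefore also hold for codes that have to transmit half of a given maximally entangled state. Throughout, $0<\ve<1$ is fixed, and implied constants may depend on $\ve$ and on the channel.

\subsection{Degradable Channels}

A channel is \emph{degradable} if $\mN^c=\mathcal D\circ\mN$ for a channel $\mathcal D$. Let $W:B\to F\otimes E'$ be an isometry for $\mathcal D$, where $E'$ is a copy of $E$. Then $I(\rho)=H(F|E')$ for one use, so $I$ is concave. Furthermore, $I_n=nQ$~\cite{DS}.

\begin{definition}\label{regular}
A degradable channel is \emph{regular} if exactly one state $\rho^*$ on $A$ has $I(\rho^*)=Q$, and $\beta=\mN(\rho^*)$ is invertible.
\end{definition}

In this case $\eta=\mN^c(\rho^*)=\mathcal D(\beta)$ is invertible too. The observable
\[
\delta=1_B\otimes\log\eta-\log\beta\otimes 1_E
\]
has mean $Q$ in the state $U\rho^*U^\dagger$. We define $V$ as its variance in that state.

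\subsection{Bounds for Finite Block Length}

The lower bound $nQ+\sqrt{nV}\,\Phi^{-1}(\ve)-O(\log n)$ is due to Beigi, Datta, and Leditzky~\cite{BDL} and to Tomamichel, Berta, and Renes~\cite{TBR}, who also matched it for the dephasing channel. For degradable channels and $\ve<1/2$, Morgan and Winter~\cite{MW} proved $Q^\ve_n\le nQ+O(\sqrt{n\log n})$. The idea of comparing a degradable channel with a symmetric one comes from their work. We know of no earlier converse that matches the lower bound for the erasure or the amplitude damping channel.

Exponential strong converses for the quantum capacity of general channels were announced in 2026 by Cheng and Tomamichel and by Beigi and Tomamichel (we credit these preprints from memory). See~\cite{Wil} for private communication over degradable channels. Theorem~\ref{general} also implies a strong converse, for which we claim no priority. None of these recent results is used below.

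Variance bounds for the log-likelihood of the output of a classical code appear in~\cite{PV}. That a little noise makes the logarithm of a state Lipschitz was used in~\cite{PW} and, for quantum states, in~\cite{DMTL}.

\section{Arbitrary Channels}

We start with two estimates. The first is a version of the Efron--Stein inequality for isometries.

\begin{lemma}\label{ES}
Let $U$ be any isometry defined on $A$, let $P=U_nU_n^\dagger$, and let $\Psi=U_n\psi$ with $\psi\in R\otimes\bA$. Let $L,L_1,\dots,L_n$ be operators on the output space of $U_n$, where $L_i$ acts trivially on site $i$. Then
\[
\|(1-P)L\Psi\|^2\le\sum_i\|(L-L_i)\Psi\|^2\ .
\]
\end{lemma}

\begin{IEEEproof}
Let $P_i$ be the projector $UU^\dagger$ on site $i$. These projectors commute, so $1-P\le\sum_i(1-P_i)$. Moreover, $(1-P_i)L_i\Psi=L_i(1-P_i)\Psi=0$.
\end{IEEEproof}

\begin{lemma}\label{logs}
Let $\mu$ and $\nu$ be states with $\mu\le c\nu$, and let $\Psi$ purify $\mu$. Then
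\[
\|(\log\mu-\log\nu)\Psi\|\le 2+\log(1+c)\ .
\]
For every $\theta>0$ there is a $\kappa$, depending only on $c$ and $\theta$, such that
\[
\|(\log\mu-\log\nu)\Psi\|^2\le\theta+\kappa\|\mu-\nu\|_1\ .
\]
\end{lemma}

\begin{IEEEproof}
Take eigenbases $|a\rangle$ of $\mu$ and $|b\rangle$ of $\nu$. As in~\cite{NS}, let $X=\log(\mu_a/\nu_b)$ with probability $\mu_a|\ip ab|^2$. The squared norm in question is $\mathbb EX^2$. We have $\mathbb Ee^{-X}\le1$ and $\mathbb Ee^X=\tr\mu^2\nu^{-1}\le c$. Hence $\Pr[|X|>x]\le(1+c)e^{-x}$, and integration gives the first claim.

By the Powers--St{\o}rmer inequality,
\[
\mathbb E(1-e^{-X/2})^2\le2-2\tr\sqrt\mu\sqrt\nu\le\|\mu-\nu\|_1\ .
\]
If $\kappa$ is large enough, then $x^2\le\frac{\theta}{1+c}(e^x+e^{-x})+\kappa(1-e^{-x/2})^2$ for all real $x$. The second claim follows.
\end{IEEEproof}

Next, we put the known coding theorem into the form in which we need it.

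\begin{lemma}\label{direct}
Fix $\theta>0$. Let $\psi\in R\otimes\bA$ be a unit vector, $\Psi=U_n\psi$, and $\Delta=\log\Psi_\bE-\log\Psi_\bB$. If $\Pr[\Delta\ge a]\ge1-\ve+\theta$ in the state $\Psi$, then $Q^\ve_n\ge a-O(\log n)$.
\end{lemma}

\begin{IEEEproof}
Choose an integer $m=O(n)$ with $|E|^ne^{-m}\le\theta/2$. For $0\le v<m$, let $\Pi_v=\{e^{-v-1}<\Psi_\bE\le e^{-v}\}$, and let
\[
T=\sum_{v=0}^{m-1}\{\Psi_\bB\le e^{-a-v}\}\otimes\Pi_v\ .
\]
This is a projector, and $f=\|T\Psi\|^2\ge1-\ve+\theta/2$. The unit vector $\chi=T\Psi/\sqrt f$ has fidelity $f$ with $\Psi$. By the Schmidt decomposition, the marginal of $\{\Psi_\bB\le e^{-a-v}\}\Psi$ on $R\bE$ has norm at most $e^{-a-v}$. The Cauchy--Schwarz inequality thus gives
\[
\chi_{R\bE}\le\frac mf\sum_ve^{-a-v}\,1_R\otimes\Pi_v\le\lambda\,1_R\otimes\Psi_\bE\ ,\qquad\lambda=\frac{m}{f}e^{1-a}\ .
\]
Let $M=\lfloor e^a/n^2\rfloor$. We may assume that $M\ge1$ and, after enlarging $R$, that $R=R_0\otimes X$ with $|R_0|=M$. The decoupling theorem~\cite{DBWR} states that, under the last displayed bound, a suitable unitary on $R$ followed by a measurement of $X$ brings $\chi_{R\bE}$ within $\sqrt{M\lambda}$ of $1_{R_0X}/|R|\otimes\chi_\bE$ in trace norm. Here $\sqrt{M\lambda}=o(1)$.

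The same operation, applied to $\Psi$, gives fidelity at least $f-o(1)$ with that product state. For large $n$, some outcome therefore leaves a pure input in $R_0\otimes\bA$ whose output on $R_0\bE$ has fidelity at least $1-\ve$ with $1_{R_0}/M\otimes\chi_\bE$. Uhlmann's theorem provides the decoder.
\end{IEEEproof}

For the converse, all we need to know about a code is contained in one vector $\phi$. Inequality \eqref{cert} below compares $\log M$ with a max-entropy of the receiver minus a min-entropy of the environment.

\begin{lemma}\label{phi}
For every code $\psi$ of size $M$ and error $\ve$, there are a state $\sigma$ on $\bE$ and vectors $\zeta$ and $\phi=\sigma^{1/2}\zeta$ in $R\otimes\bB\otimes\bE$ such that
\[
\|\phi\|\le1\ ,\qquad|\ip\phi{U_n\psi}|\ge\sqrt{1-\ve}\ ,\qquad\zeta_\bB\le1_\bB/M\ .
\]
For every space $K$, every operator $X:K\to\bB$, and every $\chi\in R\otimes K\otimes\bE$, we have
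\begin{equation}\label{cert}
|\ip\phi{X\chi}|^2\le\frac{\tr(XX^\dagger)\,\|\chi_\bE\|}{M}\ .
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $J:\bB\to R'\otimes B''$ be an isometry for the decoder. Projecting $JU_n\psi$ onto $\Omega$ and normalizing gives a vector $\Omega\otimes\xi$, with $\xi\in B''\otimes\bE$, whose overlap with $JU_n\psi$ is at least $\sqrt{1-\ve}$. Let $\sigma=\xi_\bE$. By the Schmidt decomposition, $\xi=\sigma^{1/2}\xi^0$, where $\xi^0_{B''}$ is a projector. Then $\zeta=J^\dagger(\Omega\otimes\xi^0)$ has the stated properties. Finally, $|\ip\phi{X\chi}|\le\|X^\dagger\zeta\|\,\|\sigma^{1/2}\chi\|$, which gives \eqref{cert}.
\end{IEEEproof}

These properties are preserved if $R$ is embedded in a larger space.

A code with constant error may have a coherent information far below $\log M$. The next lemma repairs this at almost no cost.

\begin{lemma}\label{expurgate}
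In the situation of Lemma~\ref{phi}, let $n\ge2$, $\ell=\log(n^2|B||E|)$, and $0<\theta<\sqrt{1-\ve}$. After enlarging $R$, there is a unit vector $\psi'\in R\otimes\bA$ with
\[
|\ip\phi{U_n\psi'}|\ge\sqrt{1-\ve}-\theta\qquad\text{and}\qquad I(\psi'_\bA)\ge\log M-\frac{2\ell\sqrt n}\theta-\log\frac{64}{\theta^2}\ .
\]
\end{lemma}

\begin{IEEEproof}
For a state $\tau$ on $n$ sites of dimension $d$, let $\tilde\tau$ be obtained by replacing each site, independently with probability $1/n$, by the maximally mixed state. Then $\tilde\tau$ is invertible and $\tilde\tau\ge(1-1/n)^n\tau\ge\tau/4$. The construction and \eqref{dom} give
\[
\frac1{nd}\,1\otimes\tilde\tau_{\setminus i}\le\tilde\tau\le d\;1\otimes\tilde\tau_{\setminus i}\ .
\]
Since the logarithm is operator monotone, $\|\log\tilde\tau-\log\tilde\tau_{\setminus i}\|\le\log(nd)$.

Fix a state $\tau$ on $\bB$. Let $L=\log\tilde\sigma-\log\tilde\tau$ and $\bar L=U_n^\dagger LU_n$. By Lemma~\ref{ES},
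\begin{equation}\label{residual}
\|LU_n-U_n\bar L\|=\|(1-P)LU_n\|\le\ell\sqrt n\ .
\end{equation}
Put $a=\log M-\log(16/\theta^2)$ and $b=a-2\ell\sqrt n/\theta$. We have
\[
\ip\phi{e^{-L}\phi}=\ip\zeta{(\tilde\tau\otimes\sigma^{1/2}\tilde\sigma^{-1}\sigma^{1/2})\zeta}\le4/M\ ,
\]
so $\|\{L<a\}\phi\|\le\theta/2$ by Markov's inequality.

We now use the argument of Davis and Kahan~\cite{DK}. Let $Y=\{L\ge a\}U_n\{\bar L<b\}$. Then $\|LY-Y\bar L\|\le\ell\sqrt n$ by \eqref{residual}, and
\[
Y=\int_0^\infty e^{-sL}(LY-Y\bar L)e^{s\bar L}\,ds\ .
\]
Hence $\|Y\|\le\ell\sqrt n/(a-b)=\theta/2$. Together, the two bounds give $|\ip\phi{U_n\{\bar L<b\}\psi}|\le\theta$. So the normalization of $\{\bar L\ge b\}\psi$ is an input in which $\bar L$ has mean at least $b$, and whose output has overlap at least $\sqrt{1-\ve}-\theta$ with $\phi$.

This input still depends on $\tau$. Its marginal on $\bA$ lies in the set of states
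\[
\mathcal K=\Big\{\rho:\ \big\|(U_n\rho U_n^\dagger)^{1/2}\phi_{\bB\bE}^{1/2}\big\|_1\ge\sqrt{1-\ve}-\theta\Big\}\ ,
\]
which does not depend on $\tau$. The set is compact, and it is convex because the root fidelity is concave. The function
\[
g(\rho,\tau)=\tr\rho_\bE\log\tilde\sigma-\tr\rho_\bB\log\tilde\tau
\]
is continuous, affine in $\rho$, and convex in $\tau$. We have shown that $\min_\tau\max_{\rho\in\mathcal K}g\ge b$. By the minimax theorem, a single $\rho\in\mathcal K$ satisfies $g(\rho,\tau)\ge b$ for all $\tau$.

Take $\tau=\rho_\bB$. Then $-\tr\rho_\bB\log\tilde\tau\le H(\rho_\bB)+\log4$. Also, $\tr\rho_\bE\log\tilde\sigma\le-H(\rho_\bE)$. Thus $I(\rho)\ge b-\log4$. By Uhlmann's theorem, $\rho$ has a purification $\psi'$ with the required overlap.
\end{IEEEproof}

\begin{theorem}\label{general}
For every channel and all $n\ge2$, we have
\[
I_n-O(\sqrt n)\ \le\ Q^\ve_n\ \le\ I_n+2\sqrt{\frac n{1-\ve}}\,\log(n^2|B||E|)+\log\frac{64}{1-\ve}\ .
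\]
\end{theorem}

\begin{IEEEproof}
For the upper bound, let $\theta\to\sqrt{1-\ve}$ in Lemma~\ref{expurgate}.

For the lower bound, let $\psi$ purify a state that attains $I_n$, and let $\Psi$ and $\Delta$ be as in Lemma~\ref{direct}. The function $-\tr\Psi_\bB\log\Psi_\bB$ is differentiable in the vector $\Psi$, even where $\Psi_\bB$ is singular. Indeed, it equals $\tr g(Y)$ for the $C^1$ function $g(s)=-\frac12s^2\log s^2$ and the Hermitian matrix $Y=\left(\begin{smallmatrix}0&K\\K^\dagger&0\end{smallmatrix}\right)$, where $K$ is $\Psi$ written as a matrix with $KK^\dagger=\Psi_\bB$. Its derivative in the direction $\Psi'$ is $-2\,\mathrm{Re}\ip{\Psi'}{(1+\log\Psi_\bB)\Psi}$. The same holds for $\bE$.

Since $\psi$ is a maximizer on the unit sphere, $U_n^\dagger\Delta\Psi$ is a multiple of $\psi$, and the factor is $\ip\Psi{\Delta\Psi}=I_n$. Therefore
\[
(\Delta-I_n)\Psi=(1-P)\Delta\Psi\ .
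\]
Let $\Delta_i=\log\Psi_{\bE\setminus i}-\log\Psi_{\bB\setminus i}$. By \eqref{dom} and Lemma~\ref{logs}, $\|(\Delta-\Delta_i)\Psi\|=O(1)$. By Lemma~\ref{ES}, $\Delta$ thus has variance $O(n)$. The claim follows from Chebyshev's inequality and Lemma~\ref{direct}.
\end{IEEEproof}

\section{Communication over Degradable Channels}

Up to and including Theorem~\ref{main}, the channel $\mN$ is regular. We call a sequence of inputs $\rho$ on $\bA$, or of their purifications, \emph{near-optimal} if $I(\rho)\ge nQ-o(n)$.

\subsection{Splitting the Output into Equal Halves}

Let the receiver toss a coin coherently. On heads he keeps $B$. On tails he applies $W$, keeps $E'$, and gives $F$ to the environment. Formally, let $C=\mathbb C\oplus F$ and $G'=B\oplus E'$, and define the isometry
\[
Z:B\to(\mathbb C\otimes B)\oplus(F\otimes E')\subseteq C\otimes G'\ ,\qquad Zb=(b\oplus Wb)/\sqrt2\ .
\]
Under $ZU$, the channel from $A$ to $G'$ is
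\[
\mS=\tfrac12\mN\oplus\tfrac12\mN^c\ .
\]
The other half, $E\otimes C=E\oplus(E\otimes F)$, sees the same channel. To check this, note that $WU$ is an isometry for $\mN^c$ with output $E'$ and environment $E\otimes F$, while $U$ is one with the minimal environment $B$. So the channel to $E\otimes F$ under $WU$ is $W'\mN(\cdot)W'^\dagger$ for an isometry $W':B\to E\otimes F$. Let $G=E\oplus W'B\subseteq E\otimes C$, and identify both $G$ and $G'$ with $B\oplus E$. Then $ZU$ maps $A$ into $G\otimes G'$, and both of its marginal channels are $\mS$.

The state $\gamma=\mS(\rho^*)$ is invertible. As a state on $G'$, it equals $\tr_CZ\beta Z^\dagger$. As a state on $G\subseteq E\otimes C$, it has the marginal $\eta$ on $E$.

\begin{lemma}\label{product}
For every $\theta>0$ there is a $\kappa$ such that, for all $n$ and all states $\rho$ on $\bA$,
\[
\frac1n\sum_i\big\|\rho_{A_i\bG_{\setminus i}}-\rho^*\otimes\rho_{\bG_{\setminus i}}\big\|_1\le\theta+\kappa\Big(Q-\frac{I(\rho)}n\Big)\ .
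\]
Here $\rho_{A_i\bG_{\setminus i}}$ is obtained from $\rho$ by applying $\mS$ to all sites except $i$.
\end{lemma}

\begin{IEEEproof}
Consider first one site and an arbitrary further system $K$. For a state $\mu$ on $A\otimes K$, let
\[
j(\mu)=H(BK)-H(EK)=H(F|E'K)\ .
\]
By strong subadditivity, a channel on $K$ cannot decrease $j$. If a measurement of $K$ leaves $A$ in the state $\mu^x$ with probability $p_x$, we thus have $j(\mu)\le\sum_xp_xI(\mu^x)\le Q$.

Since $\rho^*$ is the only maximizer, compactness gives for every $\theta'>0$ a $\kappa'$ with $\|\nu-\rho^*\|_1\le\theta'+\kappa'(Q-I(\nu))$ for all states $\nu$ on $A$. Write $\mu-\rho^*\otimes\mu_K=\sum_kO_k\otimes Y_k$, where the $O_k$ form a Hilbert--Schmidt orthonormal basis of the Hermitian operators on $A$. Measuring $K$ in an eigenbasis of $Y_k$ shows that
\[
\|Y_k\|_1=\sum_xp_x|\tr O_k(\mu^x-\rho^*)|\le\theta'+\kappa'(Q-j(\mu))\ .
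\]
Hence, whatever the dimension of $K$,
\begin{equation}\label{stable}
\|\mu-\rho^*\otimes\mu_K\|_1\le|A|^{5/2}\big(\theta'+\kappa'(Q-j(\mu))\big)\ .
\end{equation}

Now, for $T\subseteq\{1,\dots,n\}$, let $h(T)$ be the entropy of the state obtained from $\rho$ by applying $\mN$ to the sites in $T$ and $\mN^c$ to the others. The difference
\[
j_i(T)=h(T\cup\{i\})-h(T\setminus\{i\})
\]
is the value of $j$ for $A_i$, where $K$ consists of these outputs at the sites other than $i$. It is at most $Q$, and by degradability it does not increase when $T$ grows. Let $T_s$ contain each site independently with probability $s$. Then $D(s)=\sum_i\mathbb E[Q-j_i(T_s)]$ is nonnegative and nondecreasing. Since $\frac d{ds}\mathbb Eh(T_s)=\sum_i\mathbb Ej_i(T_s)$, we have $\int_0^1D(s)\,ds=nQ-I(\rho)$. Therefore
\[
D(1/2)\le2(nQ-I(\rho))\ .
\]
The $i$th norm in the statement is the average over $T_{1/2}$ of the left-hand side of \eqref{stable}, because the outputs of $\mS$ are block diagonal. The claim follows.
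\end{IEEEproof}

We can now show that the two halves agree on a log-likelihood ratio, up to a precision $w=o(\sqrt n)$. Let $Z_n=Z^{\otimes n}$.

\begin{lemma}\label{agree}
Let $\psi$ be near-optimal and $\Xi=Z_nU_n\psi$. There are a number $w=o(\sqrt n)$ with $w/\log n\to\infty$ and projectors $\Gamma_k$ on $\bG$ and $\Gamma'_k$ on $\bG'$, indexed by $O(n)$ integers $k$, such that
\begin{align}
\Big\|\Xi-\sum_k(\Gamma_k\otimes\Gamma_k')\Xi\Big\|&\to0\ ,\label{ag1}\\
(\Gamma_k\Xi)_\bE&\le n^{O(1)}e^{(k+1)w}\,\eta^{\otimes n}\ ,\label{ag2}\\
\tr\beta^{\otimes n}Z_n^\dagger\Gamma'_kZ_n&\le e^{-(k-1)w}\ .\label{ag3}
\end{align}
\end{lemma}

\begin{IEEEproof}
The marginals of $\Xi$ on $\bG$ and on $\bG'$ are both $\omega=\mS^{\otimes n}(\psi_\bA)$. Let
\[
L=\log\omega-\log\gamma^{\otimes n}\ ,\qquad L_i=\log\omega_{\setminus i}-\log\gamma^{\otimes(n-1)}\ .
\]
By \eqref{dom}, $\omega\le c\,\gamma\otimes\omega_{\setminus i}$ for a constant $c$. By Lemma~\ref{product}, the average over $i$ of $\|\omega-\gamma\otimes\omega_{\setminus i}\|_1$ tends to zero. Lemma~\ref{logs} then gives $\sum_i\|(L-L_i)\Xi\|^2=o(n)$, whichever half the operators act on. Apply Lemma~\ref{ES} to the isometry $ZU$, so that $P$ projects onto the range of $Z_nU_n$. We get
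\[
\|(1-P)L_\bG\Xi\|+\|(1-P)L_{\bG'}\Xi\|=o(\sqrt n)\ .
\]
On the other hand, $PL_\bG\Xi$ and $PL_{\bG'}\Xi$ both equal $Z_nU_n\,(\mS^{\otimes n})^\dagger(L)\,\psi$. Hence $\|(L_\bG-L_{\bG'})\Xi\|=o(\sqrt n)$.

The state $\gamma^{\otimes n}$ has $m=n^{O(1)}$ eigenspaces. Let $\hat\omega$ be the block diagonal part of $\omega$ with respect to them, and let $\hat L=\log\hat\omega-\log\gamma^{\otimes n}$. The pinching inequality gives $\omega\le m\hat\omega$. By Lemma~\ref{logs}, $\|(L-\hat L)\Xi\|=O(\log n)$ on either half, so
\[
r=\|(\hat L_\bG-\hat L_{\bG'})\Xi\|=o(\sqrt n)\ .
\]
Choose $w=o(\sqrt n)$ with $w/(r+\log n)\to\infty$. Within the support of $\hat\omega$, define for $k\ge-1$
\[
\Gamma_k=\{kw\le\hat L<(k+1)w\}\ ,\qquad\Gamma'_k=\{\hat L\ge(k-1)w\}\ .
\]
Since $\hat L\le O(n)$, only $O(n)$ values of $k$ are needed. All these projectors commute with $\hat\omega$ and $\gamma^{\otimes n}$.

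The observable $\hat L$ has the same distribution in $\omega$ as in $\hat\omega$, so $\Pr[\hat L_\bG<-w]\le e^{-w}$. The observables $\hat L_\bG$ and $\hat L_{\bG'}$ commute, and their values differ by more than $w$ with probability at most $r^2/w^2$. This proves \eqref{ag1}. The marginal of $\Gamma_k\Xi$ on $\bG$ is $\Gamma_k\omega\Gamma_k\le me^{(k+1)w}\gamma^{\otimes n}$, and tracing out $\bC$ gives \eqref{ag2}. The left-hand side of \eqref{ag3} is $\tr\gamma^{\otimes n}\Gamma_k'\le e^{-(k-1)w}\tr\hat\omega$.
\end{IEEEproof}

\subsection{The Normal Approximation}

Let $\Delta^*=\log\eta^{\otimes n}-\log\beta^{\otimes n}$ be the sum of the copies of $\delta$ on the $n$ sites. Its upper tail is at most Gaussian, even if the input is entangled.

\begin{lemma}\label{clt}
Let $\rho$ be near-optimal, and let $N$ be normal with mean $0$ and variance $V$. For every real $z$, we have in the state $U_n\rho U_n^\dagger$
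\[
\limsup_n\Pr[\Delta^*\ge nQ+z\sqrt n]\le\Pr[N\ge z]\ .
\]
\end{lemma}

\begin{IEEEproof}
Let $X_i$ be the result of measuring $\delta$ on site $i$. It takes values in a fixed finite set. The derivative of $I$ at $\rho^*$ towards a state $\nu$ is $\tr\nu U^\dagger\delta U-Q$, and it cannot be positive. Thus $U^\dagger\delta U\le Q$. Conditioned on $X_1,\dots,X_{i-1}$, site $i$ is still the output of some input state. Hence
\[
m_i=\mathbb E[X_i|X_1,\dots,X_{i-1}]\le Q\ .
\]
By Lemma~\ref{product}, $\frac1n\sum_i\mathbb E(Q-m_i)\to0$. So $\frac1n\sum_im_i^2\to Q^2$ in probability.

Fix a site $k$, and let $\rho^x$ be the state of the other $n-1$ inputs given $X_k=x$. Removing one site and conditioning on $X_k$ changes each entropy by $O(1)$ on average over $x$. Hence $\mathbb E_xI(\rho^x)\ge nQ-o(n)$. Lemma~\ref{product}, applied to $\rho^x$ and averaged over $x$, gives
\[
\frac1n\sum_{i\ne k}\mathbb E_x\|\rho^x_{A_i}-\rho^*\|_1\to0
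\]
uniformly in $k$. Put $Y_i=X_i^2-V-Q^2$, which has mean zero for the input $\rho^*$. It follows that $n^{-2}\sum_{i,k}\mathbb EY_iY_k\to0$. So $\frac1n\sum_iX_i^2\to V+Q^2$ in probability.

The variables $X_i^2-\mathbb E[X_i^2|X_1,\dots,X_{i-1}]$ are bounded and orthogonal, so their average tends to zero in probability. Altogether, the average conditional variance of the bounded martingale differences $X_i-m_i$ tends to $V$ in probability. Under this condition, the martingale central limit theorem~\cite[Cor.~3.1]{HH} states that $n^{-1/2}\sum_i(X_i-m_i)$ converges in distribution to $N$. Since $\sum_iX_i\le nQ+\sum_i(X_i-m_i)$, the claim follows.
\end{IEEEproof}

We now have everything needed for the main result.

\begin{theorem}\label{main}
For every regular degradable channel and every $0<\ve<1$, we have
\[
Q^\ve_n=nQ+\sqrt{nV}\,\Phi^{-1}(\ve)+o(\sqrt n)\ .
\]
\end{theorem}

\begin{IEEEproof}
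The lower bound, known from~\cite{BDL,TBR}, follows from Lemma~\ref{direct} for the input $(\rho^*)^{\otimes n}$ and the central limit theorem.

For the upper bound, take codes with $\log M=Q^\ve_n\ge nQ-O(\sqrt n)$, and let $\phi$ be as in Lemma~\ref{phi}. Lemma~\ref{expurgate} with $\theta=n^{-1/4}$ gives near-optimal inputs $\psi$ such that $\Psi=U_n\psi$ satisfies
\begin{equation}\label{overlap}
|\ip\phi\Psi|\ge\sqrt{1-\ve}-o(1)\ .
\end{equation}
Apply Lemma~\ref{agree} to these inputs. Let $\Pi^\bB_u$ and $\Pi^\bE_v$ be the eigenprojectors of $\beta^{\otimes n}$ and $\eta^{\otimes n}$ for the eigenvalues $e^{-u}$ and $e^{-v}$. There are $n^{O(1)}$ of them. Let
\[
T=\{\Delta^*<\log M-3w\}=\sum_{u-v<\log M-3w}\Pi^\bB_u\otimes\Pi^\bE_v\ .
\]
Since $\Psi=Z_n^\dagger\Xi$, it follows from \eqref{ag1} that
\begin{equation}\label{sum}
\ip\phi{T\Psi}=\sum_{u-v<\log M-3w}\ \sum_k\ip\phi{X_{uk}\chi_{vk}}+o(1)\ ,
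\end{equation}
where
\[
X_{uk}=\Pi_u^\bB Z_n^\dagger\Gamma_k':\ \bC\otimes\bG'\to\bB\ ,\qquad\chi_{vk}=\Pi_v^\bE\Gamma_k\Xi\ .
\]
Here we moved $\Pi^\bE_v$ past $Z_n^\dagger\Gamma'_k$, which does not act on $\bE$. We did not move it past $\Gamma_k$.

From $\Pi_u^\bB\le e^u\beta^{\otimes n}$ and \eqref{ag3}, and from \eqref{ag2}, we get
\[
\tr X_{uk}X_{uk}^\dagger\le e^{u-(k-1)w}\ ,\qquad\|(\chi_{vk})_\bE\|\le n^{O(1)}e^{(k+1)w-v}\ .
\]
The index $k$ cancels in the product. By \eqref{cert}, every term of \eqref{sum} satisfies
\[
|\ip\phi{X_{uk}\chi_{vk}}|^2\le n^{O(1)}e^{u-v+2w}/M\le n^{O(1)}e^{-w}\ .
\]
There are $n^{O(1)}$ terms, and $w/\log n\to\infty$. Hence $\ip\phi{T\Psi}\to0$. Since $\|\phi\|\le1$, \eqref{overlap} now gives
\[
\Pr[\Delta^*\ge\log M-3w]=\|(1-T)\Psi\|^2\ge1-\ve-o(1)\ .
\]
For any $z>\sqrt V\,\Phi^{-1}(\ve)$, we have $\Pr[N\ge z]<1-\ve$, also if $V=0$. By Lemma~\ref{clt}, $\log M-3w<nQ+z\sqrt n$ for all large $n$. As $w=o(\sqrt n)$, the theorem follows.
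\end{IEEEproof}

\subsection{Examples}

The erasure channel with $0<p<1/2$ is degradable and has $I(\rho)=(1-2p)H(\rho)$. It is therefore regular, with $\rho^*=1/d$. On its outputs, $\delta$ takes the value $-\log d$ if an erasure occurs and $\log d$ otherwise. So $V=4p(1-p)\log^2d$, and $Q^\ve_n$ is given by \eqref{erasure}.

A degradable channel is regular whenever no singular input attains $Q$. Indeed, if there were two maximizers, then by concavity $I$ would be constant between them. As $I$ is real analytic on the invertible states, it would stay constant along this line up to a singular state, which by continuity would be a maximizer too. For a qubit input, the singular states are pure and have $I=0$. So \emph{every degradable channel with a qubit input and $Q>0$ is regular}.

This includes the amplitude damping channel, with $U|0\rangle=|00\rangle$ and $U|1\rangle=\sqrt t\,|10\rangle+\sqrt{1-t}\,|01\rangle$ for $1/2<t<1$~\cite{GF}. Here $\rho^*=\mathrm{diag}(1-q,q)$, where $q$ maximizes $h_2(tq)-h_2((1-t)q)$ and $h_2$ is the binary entropy. The outputs $\beta$ and $\eta$ are diagonal, with $\beta_1=tq$ and $\eta_1=(1-t)q$. The dispersion is the variance of $\log(\eta_y/\beta_x)$, where $(x,y)$ equals $(0,0)$, $(1,0)$, and $(0,1)$ with probabilities $1-q$, $tq$, and $(1-t)q$.

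For a classical channel with several optimal inputs, the normal approximation remains true with the smallest or the largest of their variances~\cite{PPV}. The quantum situation is different.

\begin{theorem}\label{counter}
There are a degradable channel, which has an invertible optimal input, and a constant $c>0$ such that $Q_n^{0.4}\ge nQ+c\sqrt n$ for all large $n$. In particular, the formula of Theorem~\ref{main} fails for this channel for every $V\ge0$.
\end{theorem}

\begin{IEEEproof}
The input consists of three qubits. The channel tosses two fair coins. Their values, and all measurement results below, are given to both the receiver and the environment.
\begin{itemize}
\item If the first coin shows heads, qubit 1 goes to the receiver and qubit 2 is measured in the standard basis. Otherwise, qubit 1 is measured in the standard basis and qubit 2 in the Hadamard basis.
\item If the second coin shows heads, qubit 3 goes to the receiver. Otherwise, it goes to the environment.
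\end{itemize}
The receiver simulates the environment by discarding qubit 1, if he has it, and inverting the second coin. So the channel is degradable. Its coherent information is one half of a conditional entropy of qubit 1. Hence $Q=\frac12\log2$, which is attained by the maximally mixed input.

For $n$ uses, let the qubits 1 be maximally mixed. Independently, let the $2n$ qubits 2 and 3 hold, in the standard basis, a uniformly random word from the row space of a binary $n\times2n$ matrix. Let $J_1$ and $J_2$ be the sets of uses in which the first and the second coin show heads. Write $\rk(J,J')$ for the rank of the columns that belong to qubit 2 in the uses $J$ and to qubit 3 in the uses $J'$. Given the coins, both outputs are uniform on their supports. The coins and the Hadamard results contribute equally to both. So the observable of Lemma~\ref{direct} takes the value
\[
\Delta=\big(|J_1|+\rk(J_1,J_2)-\rk(J_1,J_2^c)\big)\log2\ .
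\]
For a uniformly random matrix, the rank of $k$ given columns falls short of $\min\{k,n\}$ by at most $1$ on average, since the smaller of the two kernels has expected size at most $2$. Fix a matrix for which the two shortfalls in $\Delta$ have an expected sum of at most $2$. Then $2(\Delta-nQ)/(\sqrt n\log2)$ converges in distribution to
\[
g(x,y)=x+\min\{x+y,0\}-\min\{x-y,0\}\ ,
\]
where $x$ and $y$ are independent and standard normal. On the four sectors between the diagonals, taken counterclockwise from the positive $x$-axis, $g$ equals $x$, $y$, $x+2y$, and $2x+y$. It is thus positive exactly for polar angles between $-\arctan2$ and $\pi/2+\arctan2$. Hence
\[
\Pr[g>0]=\frac14+\frac{\arctan2}\pi>0.602\ .
\]
For some $c'>0$ and all large $n$, we get $\Pr[\Delta\ge nQ+c'\sqrt n]\ge0.601$. The claim follows from Lemma~\ref{direct}.
\end{IEEEproof}

Qubits 2 and 3 add nothing to the capacity. They add fluctuations, and they do so mostly when qubit 1 has been unlucky. This resembles the timid/bold coding of Wagner, Shende, and Altu\u{g}~\cite{WSA}, but no feedback is used.

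\section{Conclusions}

For a regular degradable channel, the single-serving quantum capacity of $n$ uses obeys a normal approximation with a single-letter dispersion, and random codes are optimal to second order. For every channel, it equals the $n$-letter coherent information up to $O(\sqrt n\log n)$.

We leave open whether this logarithm can be removed, and how large the remainder in Theorem~\ref{main} is. It also remains to find the second-order term of degradable channels that are not regular. By Theorem~\ref{counter}, it is in general not given by a Gaussian quantile.

\end{document}
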